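\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{eg}[theorem]{Example}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Dpst}{D_{\mathrm{pst}}}
\newcommand{\DdR}{D_{\mathrm{dR}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title{Galois representations of hypersurfaces: a Torelli theorem for point counts}
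\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that almost every smooth hypersurface over a number field is determined by its numbers of points modulo primes. Fix the dimension $n\geq2$ and the degree $d\geq3$, excluding finitely many pairs $(n,d)$, none of which is of general type. For a set of hypersurfaces $X$ of density one, any smooth hypersurface of the same dimension and degree which has as many points as $X$ at a set of primes of positive upper density is isomorphic to $X$. This gives an unconditional isogeny theorem, of the kind predicted by the Tate conjecture, without any use of abelian varieties. We deduce it from a Torelli theorem for the local Galois representations at one prime.
\end{abstract}

\section{Introduction}\label{intro}

A \emph{smooth hypersurface} of dimension $n$ and degree $d$ over a field $K$ is a smooth subscheme of $\mathbb{P}^{n+1}_K$ of the form
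\[
X_f: f(x_0,\dots,x_{n+1})=0,
\]
with $f$ homogeneous of degree $d$. Such a form has $N=\binom{n+1+d}{d}$ coefficients. The forms with $X_f$ smooth are the points of an affine open subscheme $U\subset\mathbb{A}^N_\Z$, the complement of the discriminant.

The cohomology of $X_f$ is the sum of the powers of the hyperplane class and of the \emph{primitive cohomology}, which lies in degree $n$ and has dimension
\[
b=\frac{(d-1)^{n+2}+(-1)^n(d-1)}{d}.
\]
If $K=\C$, the primitive cohomology is a rational Hodge structure $H_f$. For any $K$, and any prime $\ell$ invertible in $K$, it gives a representation
\[
V_{f,\ell}=H^n_{\mathrm{prim}}(X_{f,\overline K},\Q_\ell)
\]
of $G_K=\Gal(\overline K/K)$. As $f$ varies, these are the fibres of a variation of Hodge structures $\mathbb{H}$ and of a lisse sheaf $\mathbb{V}_\ell$ on $U$. We write $\mathcal V$ for the primitive de Rham bundle on $U_\Q$, with its Hodge filtration and Gauss--Manin connection.

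Let $K$ now be a number field, and let $v\nmid\ell$ be a prime of good reduction, with residue field $k_v$ of order $q$. Then
\begin{equation}\label{count}
\#X_f(k_v)=1+q+\dots+q^n+(-1)^n\tr(\Frob_v\mid V_{f,\ell}),
\end{equation}
where $\Frob_v$ is a geometric Frobenius. So the point counts determine $V_{f,\ell}$ up to semisimplification. The problem we consider is whether they determine $X_f$.

Conjecturally, two hypersurfaces with the same point counts have the same motive, and so the same Hodge structure. This is the isogeny form of the Tate conjecture. In turn, the Hodge structure determines a very general complex hypersurface for all but finitely many $(n,d)$, by Donagi \cite{Donagi}, Cox and Green \cite{CG} and Voisin \cite{Voisin}. The first step is a theorem of Faltings \cite{Faltings} for abelian varieties, and it extends to varieties whose cohomology comes from abelian varieties, such as K3 surfaces and cubic fourfolds \cite{Andre}. Beyond such cases it is open, and to our knowledge no hypersurface outside them was known to be determined by its point counts.

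The closest earlier result is due to Lawrence and Venkatesh \cite{LV}. For $n$ large and $d$ large in terms of $n$, they prove that the hypersurfaces with good reduction outside a fixed finite set of primes are not Zariski dense. They do so by bounding the locus on which the semisimplified Galois representation is constant.

Here we solve the problem for a set of hypersurfaces of density one. The second hypersurface is arbitrary: we assume nothing about its height or its reduction. From \cite{LV} we take the idea of combining a $p$-adic period map, the centraliser of Frobenius and the Ax--Schanuel theorem of Bakker and Tsimerman \cite{BT}. We apply it to pairs of hypersurfaces. To allow bad reduction we use a theorem of Shimizu \cite{Shimizu}, as Betts and Stix do in \cite{BS}. The idea of controlling a countable union of special loci by showing that it is $p$-adically nowhere dense appears in the work of Maulik and Poonen \cite{MP}.

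The results are stated in Section \ref{statement}. Section \ref{frobenius} contains the estimates for the period domain and for the centraliser of Frobenius. In Section \ref{inertia} we use the action of inertia to confine the second hypersurface to a $p$-adically compact set. Section \ref{periods} shows that an analytic family of coincidences between periods comes from an algebraic correspondence. The proofs are completed in Section \ref{proof}, and Section \ref{applications} lists some consequences.

\section{Statement of the main results}\label{statement}

Throughout, $K$ is a number field, $\ell$ is a fixed odd prime, and we assume that
\[
n\geq2\qquad\text{and}\qquad n(d-2)\geq5. \quad(*)
\]
Among the hypersurfaces with $n\geq2$ and $d\geq3$, this leaves out only cubic surfaces, quartic surfaces, cubic threefolds and cubic fourfolds.

Let $G$ be the identity component of the isometry group of the cup product on $H_f\otimes\C$. Thus $G=\mathrm{SO}_b$ for even $n$ and $G=\mathrm{Sp}_b$ for odd $n$. Let $\check D$ be the $G$-orbit of the Hodge flag. We use $(*)$ through the following proposition.

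\begin{prop}\label{large}
\leavevmode
\begin{enumerate}
\item The identity component of the Zariski closure of the monodromy group of $\mathbb H$ is $G$.
\item We have $b\geq42$ and $\dim\check D>N+b+1$.
\end{enumerate}
\end{prop}

Let $p\neq\ell$ be a prime. We call $\bar f\in U(\F_p)$ \emph{regular} if every positive power of Frobenius has at least $b-1$ distinct eigenvalues on $V_{\bar f,\ell}$. Let $\Omega_p\subset U(\Z_p)$ be the set of forms with regular reduction. It is compact and open in $\Z_p^N$, to which we give the Haar probability measure.

\begin{prop}\label{regular}
For every $\varepsilon>0$ there is a prime $\mathfrak p$ of $K$, with $K_{\mathfrak p}=\Q_p$ and $p\neq\ell$, such that $\Omega_p$ has measure greater than $1-\varepsilon$.
\end{prop}

Both propositions are proved in Section \ref{frobenius}.

We say that $(n,d)$ is a \emph{Torelli pair} if the following holds for all $f\in U(\C)$ outside a countable union of proper closed subvarieties: whenever $f'\in U(\C)$ and $H_{f'}\cong H_f$ as rational Hodge structures, we have $X_{f'}\cong X_f$. By Donagi's theorem \cite{Donagi}, in the form recalled in the introduction of \cite{Voisin}, a pair satisfying $(*)$ is a Torelli pair except possibly when
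\[
d\mid n+2,\qquad d=4\text{ and }4\mid n,\qquad\text{or}\qquad d=6\text{ and }n\equiv1\pmod 6.
\]
In particular every pair with $d>n+2$ is a Torelli pair. By \cite{CG} and \cite{Voisin}, so are all but finitely many of the pairs satisfying $(*)$.

We order the forms in $\OO_K^N$ by the largest archimedean absolute value of their coefficients, and densities of sets of forms refer to this ordering. The main theorem is as follows.

\begin{theorem}\label{main}
There is a set $\mathcal G\subset\OO_K^N\cap U(K)$ of density one with the following property. Let $f\in\mathcal G$ and $f'\in U(K)$, and suppose that
\[
\#X_f(k_v)=\#X_{f'}(k_v)
\]
for a set of primes $v$ of positive upper density. Then:
\begin{enumerate}
\item for every embedding $\sigma:K\to\C$, the rational Hodge structures $H_{\sigma f}$ and $H_{\sigma f'}$ are isomorphic;
\item if $(n,d)$ is a Torelli pair, $X_f$ and $X_{f'}$ are projectively equivalent over $K$.
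\end{enumerate}
\end{theorem}

The theorem comes from a local statement. A \emph{Hodge correspondence} is an irreducible closed subvariety $S\subset(U\times U)_\C$ which dominates the first factor and satisfies $H_f\cong H_{f'}$ for all $(f,f')\in S(\C)$. Two Galois representations are \emph{potentially isomorphic} if their restrictions to some open subgroup are isomorphic.

\begin{theorem}\label{local}
Let $p\neq\ell$. There is a closed set $E_p\subset\Omega_p$ of measure zero with the following property. Let $f\in\Omega_p\setminus E_p$ and $f'\in U(\Q_p)$. Suppose that $V_{f',p}$ is potentially isomorphic to $V_{f,p}$, and that inertia acts on $V_{f',\ell}$ through a finite group. Then:
\begin{enumerate}
\item for every field isomorphism $\iota:\C_p\to\C$, the point $(\iota f,\iota f')$ lies on a Hodge correspondence;
\item if $(n,d)$ is a Torelli pair, $X_f$ and $X_{f'}$ are projectively equivalent over $\overline\Q_p$.
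\end{enumerate}
\end{theorem}

In outline, the argument runs as follows. The condition at $\ell$ places $f'$ in one of finitely many $p$-adic polydiscs. On each of them, the condition at $p$ says that the Hodge flags of $f$ and $f'$ are matched by a linear map taken from a fixed space of dimension at most $b+2$. For $f$ outside a closed set of measure zero, any solution of these equations can be continued analytically as $f$ varies. A family of solutions of this size contradicts the Ax--Schanuel theorem, unless the two monodromy representations agree, up to finite index, along its Zariski closure.

\begin{eg}
For quintic surfaces we have $N=56$, $b=52$ and $\dim\check D=182$, and $(2,5)$ is a Torelli pair. So for almost every quintic surface $X/\Q$, every smooth quintic surface over $\Q$ which is not isomorphic to $X$ has a different number of points modulo $p$ for a set of primes $p$ of density one.
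\end{eg}

\begin{rmk}
Some exceptions to Theorem \ref{main}(2) are unavoidable, because a hypersurface and any twist of it have the same point counts at a set of primes of positive density. Part (1) is expected to hold for every $f$ with large Galois image. We do not prove this, and we obtain no rate of convergence for the density.
\end{rmk}

\section{The monodromy and the action of Frobenius}\label{frobenius}

This section proves the two propositions above, and then bounds the centraliser of crystalline Frobenius on $\Omega_p$.

\subsection{Proof of Propositions \ref{large} and \ref{regular}}

\begin{proof}[Proof of Proposition \ref{large}]
We begin with (2), and first show that $b\geq42$ and $N\leq2b$. For each $d$, the pair satisfying $(*)$ with $n$ minimal is $(5,3)$, $(3,4)$, or $(2,d)$ with $d\geq5$. In the first two cases $(N,b)$ is $(84,42)$ and $(70,60)$. In the third,
\[
N\leq\frac{(d+2)^3}{6}<\frac{d^3}{2},\qquad b\geq\frac{(d-1)^4}{d}>\frac{2d^3}{5}\geq 50.
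\]
When $n$ increases by one, $N$ is multiplied by $1+d/(n+2)\leq1+d/4$. At the same time $b$ is replaced by $(d-1)(b\pm1)\geq\frac9{10}(d-1)b$. Since $\frac9{10}(d-1)\geq1+d/4$ for $d\geq3$, both claims follow by induction. It is now enough to show that $\dim\check D>3b+1$.

If $n$ is odd, $\check D$ maps onto the Lagrangian Grassmannian, whose dimension is $b(b+2)/8>3b+1$.

If $n$ is even, put $a=\dim F^{n/2+1}$. Then $a\leq b/2$, and $\check D$ maps onto a component of the variety of isotropic $a$-planes, of dimension
\[
\psi(a)=ab-\frac{a(3a+1)}{2}.
\]
By Griffiths \cite{Griffiths}, the primitive Hodge number $h^{n-j,j}$ is the coefficient of $t^{(j+1)d-n-2}$ in $(1+t+\dots+t^{d-2})^{n+2}$. This polynomial is symmetric and unimodal. For $j=n/2-1$ the exponent is $n(d-2)/2-2$, which lies between $1$ and half the degree. Therefore $a\geq h^{n/2+1,n/2-1}\geq n+2\geq4$. The function $\psi$ is concave, and both $\psi(4)=4b-26$ and $\psi(b/2)=b(b-2)/8$ exceed $3b+1$. This proves (2).

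For (1), the monodromy group has finite index in the isometry group of the primitive lattice \cite{Beauville}. For even $n$ this lattice is indefinite, because $h^{n/2+1,n/2-1}$ and $h^{n/2,n/2}$ are both positive. So (1) follows from Borel's density theorem.
\end{proof}

\begin{proof}[Proof of Proposition \ref{regular}]
The characteristic polynomials of Frobenius on $\mathbb V_\ell$ have rational coefficients, so a quotient of two eigenvalues has degree at most $b^2$ over $\Q$. Let $M$ be a common multiple of the orders of all roots of unity of degree at most $b^2$. Let $B\subset\GL_b$ be the Zariski closed set of those $g$ for which $g^M$ has at most $b-2$ distinct eigenvalues. A point of $U(\F_p)$ whose Frobenius is not in $B$ is regular.

Let $\Gamma\subset\GL_b(\Q_\ell)$ be the image of the fundamental group of $U_{\OO_K[1/\ell]}$. It is a compact $\ell$-adic Lie group, and $B\cap\Gamma$ is a closed analytic subset. Suppose that this subset has positive measure. Then it contains a coset $g\Gamma'$ of an open subgroup, so $B\supset gG$ by Proposition \ref{large}(1). Now $g$ is a similitude and $B$ is stable under scalars. Hence $B$ contains a connected component of $\mathrm O_b$ or $\mathrm{Sp}_b$. But each component has elements whose eigenvalues are pairs $t_i^{\pm1}$, with the $t_i$ arbitrary, together with at most two eigenvalues $\pm1$. For general $t_i$ such an element is not in $B$. So $B\cap\Gamma$ has measure zero.

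It follows that, in some finite quotient of $\Gamma$, the image of $B\cap\Gamma$ has proportion less than $\varepsilon/3$. By the Chebotarev theorem for schemes \cite{SerreZeta}, the closed points of $U_{\OO_K[1/\ell]}$ with Frobenius in $B$ have upper Dirichlet density less than $\varepsilon/3$. The unramified primes of degree one have density one in $K$. So for infinitely many of them, $U(\F_p)$ has fewer than $\frac23\varepsilon p^N$ points that are not regular. As $\#U(\F_p)\sim p^N$, the proposition follows.
\end{proof}

\subsection{The centraliser of Frobenius}

Let $L/\Q_p$ be finite and let $V$ be a de Rham representation of $G_L$. Fontaine's module $\Dpst(V)$ is a vector space over $\Q_p^{nr}$ with a semilinear Frobenius $\varphi$, and
\[
\Dpst(V)\otimes_{\Q_p^{nr}}\overline\Q_p=\DdR(V)\otimes_L\overline\Q_p.
\]
A potential isomorphism of representations induces an isomorphism of these modules which commutes with $\varphi$ and respects the filtration on the right hand side.

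\begin{lemma}\label{centraliser}
Let $f\in\Omega_p$. The endomorphisms of $\Dpst(V_{f,p})$ that commute with $\varphi$ form a $\Q_p$-vector space of dimension at most $b+2$.
\end{lemma}

\begin{proof}
We argue as in \cite[Lemma 2.1]{LV}. By the crystalline comparison theorem \cite{FaltingsCris}, we have $\Dpst(V_{f,p})=D_0\otimes_{\Q_p}\Q_p^{nr}$, where $D_0$ is the primitive crystalline cohomology of the reduction. Its Frobenius $\varphi_0$ has the same characteristic polynomial as the $\ell$-adic Frobenius \cite{KM}.

Take finitely many endomorphisms that commute with $\varphi$ and are linearly independent over $\Q_p$. They are defined over an unramified extension $L_0$, of degree $e$ say. Being fixed by the semilinear action of $\varphi$, they remain independent over $L_0$. They commute with the linear map $\varphi_0^e$ on $D_0\otimes L_0$. This map has at least $b-1$ distinct eigenvalues, so its centraliser has dimension at most $(b-2)+4$.
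\end{proof}

\section{The inertia action near the boundary}\label{inertia}

The set $U(\Q_p)$ is not compact, and the form $f'$ of Theorem \ref{local} may be arbitrarily close to the discriminant. We show that it can only approach the part of the boundary across which the local systems extend. This is a $p$-adic counterpart of Griffiths' properness theorem for period maps \cite{GriffithsIII}.

Fix $p\neq\ell$. Let $U_1\to U_{\Q_p}$ be a finite \'etale cover on which the integral primitive cohomology modulo $\ell$ is constant. There are only finitely many extensions of $\Q_p$ of bounded degree, so we can choose a finite extension $L/\Q_p$ such that every point of $U(\Q_p)$ lifts to $U_1(L)$. We now regard $U_1$ as a variety over $L$. Let $Y$ be a smooth projective compactification of it whose boundary is a strict normal crossings divisor.

The monodromy of $\mathbb V_\ell$ on $U_1$ lies in $1+\ell M_b(\Z_\ell)$, which is a torsion-free pro-$\ell$ group. After an embedding of $L$ into $\C$, the local monodromies of $\mathbb H$ around the boundary components are quasi-unipotent and congruent to $1$ modulo $\ell$. So they are unipotent.

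Let $U_2\subset Y$ be the complement of the boundary components with non-trivial local monodromy. It contains $U_1$. By comparison with singular cohomology and purity of the branch locus, $\mathbb V_p$ extends to a lisse sheaf on $U_2$.

\begin{lemma}\label{compact}
The points $y\in U_1(L)$ at which inertia acts on $\mathbb V_\ell$ through a finite group all lie in one compact subset of $U_2(L)$.
\end{lemma}

\begin{proof}
Since $Y(L)$ is compact, it suffices to show that any limit $z\in Y(L)$ of such points lies in $U_2$. Choose an affine neighbourhood of $z$ and local parameters $t_1,\dots,t_N$ at $z$, such that the boundary is $t_1\cdots t_r=0$. Put $A=\OO_L[[t_1,\dots,t_N]]$, and let $\varpi$ be a uniformiser of $L$. After dividing the $t_i$ by a power of $p$, the Taylor expansions of the regular functions on this neighbourhood lie in $A[1/p]$. We obtain a morphism
\[
\Spec A[1/(\varpi t_1\cdots t_r)]\longrightarrow U_1,
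\]
and the points with coordinates in $\varpi\OO_L$ form a neighbourhood of $z$ in $Y(L)$.

Pull back $\mathbb V_\ell$ and pass to the strict henselisation of $A$. By Abhyankar's lemma \cite[XIII, \S5]{SGA1}, the monodromy factors through the group $\Z_\ell(1)^{r+1}$ given by the $\ell$-power roots of $\varpi,t_1,\dots,t_r$. Fix a generator of $\Z_\ell(1)$, and let $T_0,\dots,T_r$ be the resulting commuting operators. Restriction to $\overline L[[t_1,\dots,t_N]]$ identifies $T_1,\dots,T_r$, for a suitable choice of generator, with the local monodromies of $\mathbb H$ at $z$.

Let $y$ be a point as in the statement, close to $z$, and put $a_i=v_L(t_i(y))$. The image of inertia at $y$ is topologically generated by $T_0T_1^{a_1}\cdots T_r^{a_r}$. It is finite and torsion-free, so this product is $1$. As $y$ tends to $z$, all the $a_i$ tend to infinity. Comparing two such points therefore gives
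\[
c_1\log T_1+\dots+c_r\log T_r=0\qquad\text{with all }c_i>0.
\]
By a theorem of Cattani and Kaplan \cite{CK}, the weight filtration of $\sum c_i\log T_i$ is the same for all $c\in\R_{>0}^r$. A nilpotent operator is zero exactly when its weight filtration is trivial. So the sum vanishes for all $c\in\R_{>0}^r$, and $T_1=\dots=T_r=1$. Hence $z\in U_2$.
\end{proof}

\section{The period maps}\label{periods}

We first recall two theorems, one on $p$-adic and one on complex period maps. All polydiscs are closed.

\begin{theorem}[Liu--Zhu, Shimizu]\label{padic}
Let $W$ be a smooth variety over a finite extension $L$ of $\Q_p$. Let $\mathbb L$ be a lisse $\Q_p$-sheaf on $W$ which is de Rham at some closed point of each connected component.
\begin{enumerate}
\item The sheaf $\mathbb L$ is de Rham. It has an associated vector bundle $\DdR(\mathbb L)$ on $W^{\mathrm{an}}$, with an integrable connection and a filtration by subbundles, whose formation commutes with pullback.
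\item Each $y_0\in W(L)$ has a polydisc neighbourhood $\B$ on which the connection is trivial, and such that for all $y\in\B(L)$ parallel transport induces an isomorphism $\Dpst(\mathbb L_{y_0})\to\Dpst(\mathbb L_y)$ commuting with $\varphi$.
\end{enumerate}
\end{theorem}

Part (1) is proved in \cite{LZ}. Part (2) is the potential horizontal semistability theorem of \cite{Shimizu}; see also \cite[\S3]{BS}. By Scholze's relative comparison theorem \cite{Scholze}, over $U$ the filtered connection $\DdR(\mathbb V_p)$ is the analytification of $\mathcal V$.

\begin{theorem}[Bakker--Tsimerman {\cite[Theorem 1.1]{BT}}]\label{AS}
Let $S$ be a smooth connected complex variety with a polarised integral variation of Hodge structures, and let $z\in S$. Let $\check D_S$ be the orbit of the Hodge flag at $z$ under the connected algebraic monodromy group, and let $\Psi:(S,z)\to\check D_S$ be the germ of the period map. Let $Z\subset\check D_S$ be a closed algebraic subset. If an irreducible component $T$ of the germ $\Psi^{-1}(Z)$ is Zariski dense in $S$, then
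\[
\dim T\leq\dim S-\codim Z.
\]
\end{theorem}

\subsection{Continuation of solutions}

Write $\B^m$ for the unit polydisc of dimension $m$. In the next lemma it matters that $E$ is closed, since a set of measure zero may contain every rational point.

\begin{lemma}\label{sections}
Let $L'/\Q_p$ be finite, and let $\Sigma\subset\B^N\times\B^m$ be a closed analytic subset defined over $L'$. There is a closed set $E\subset\Z_p^N$ of measure zero such that every point of $\Sigma(L')$ above $\Z_p^N\setminus E$ lies on a local analytic section of the projection $\Sigma\to\B^N$.
\end{lemma}

\begin{proof}
We use Noetherian induction, and may assume that $\Sigma$ is reduced and irreducible. Outside a proper closed analytic subset $\Sigma_1$, it is smooth and the differential of the projection has constant rank $r$. Let $E_1$ be the set given by the lemma for $\Sigma_1$. If $r=N$, the implicit function theorem shows that we can take $E=E_1$.

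Suppose that $r<N$. Let $E_0$ be the intersection of $\Z_p^N$ with the image of $(\Sigma\setminus\Sigma_1)(L')$. By the constant rank theorem, this image is covered by countably many zero sets of non-zero analytic functions on polydiscs in $(L')^N$. Each of these meets $\Q_p^N$ in a set of measure zero. So $E_0$ has measure zero.

Writing the coordinates in a $\Z_p$-basis of $\OO_{L'}$, we see that $E_0$ is subanalytic. By \cite[\S3]{DvdD}, a subanalytic subset of $\Z_p^N$ is a finite union of analytic manifolds, and its closure is subanalytic of the same dimension. Hence $E_0$ and its closure have dimension less than $N$, and we take $E=\overline{E_0}\cup E_1$.
\end{proof}

\subsection{Construction of a Hodge correspondence}

\begin{prop}\label{key}
Let $\B_0\subset U_{\C_p}^{\mathrm{an}}$ be a polydisc of dimension $N$, and let $s:\B_0\to U_{\C_p}^{\mathrm{an}}$ be an analytic map. Suppose that there are horizontal maps
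\[
h_1,\dots,h_c:s^*\mathcal V\longrightarrow\mathcal V|_{\B_0},\qquad c\leq b+2,
\]
and analytic functions $\lambda_j$ on $\B_0$ such that $\sum\lambda_jh_j$ is an isomorphism of filtered bundles. Then every isomorphism $\iota:\C_p\to\C$ takes the Zariski closure of the graph of $s$ to a Hodge correspondence.
\end{prop}

\begin{proof}
Let $S$ be this Zariski closure. Its ideal is the kernel of the map from $\OO((U\times U)_{\C_p})$ to the domain $\OO(\B_0)$. So $S$ is irreducible, and it dominates the first factor. Choose $u\in\B_0(\C_p)$ such that $z=(u,s(u))$ is a smooth point of $S$. Taylor expansion at $u$ gives a surjection
\[
\gamma:\widehat\OO_{S,z}\longrightarrow\widehat\OO_{U,u}
\]
which is injective on $\OO(S)$. From here on we only use $S$ and the formal expansions of $s$, $h_j$ and $\lambda_j$ at $u$. We transport them to $\C$ by $\iota$.

Let $\widetilde S\to S$ be a projective resolution which is an isomorphism near $z$. The two projections give variations $\mathbb H_1,\mathbb H_2$ on $\widetilde S$. Let $W_1,W_2$ be their complex fibres at $z$, and let $\mathfrak g_1,\mathfrak g_2$ be the corresponding copies of the Lie algebra of $G$. These are simple, as $b\geq42$. Let $\mathfrak h\subset\mathfrak g_1\oplus\mathfrak g_2$ be the Lie algebra of the algebraic monodromy group of $\mathbb H_1\oplus\mathbb H_2$.

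The first projection is dominant, so the image of $\pi_1(\widetilde S)$ has finite index in $\pi_1(U_\C)$. By Proposition \ref{large}(1), $\mathfrak h$ maps onto $\mathfrak g_1$. Thus $\mathfrak h\cap\mathfrak g_1$ is an ideal of $\mathfrak g_1$, and it is either $\mathfrak g_1$ or $0$.

Suppose first that $\mathfrak g_1\subset\mathfrak h$. Then the orbit in Theorem \ref{AS} is a product $\check D\times\check D_2$, where $\check D_2$ is a variety of flags in $W_2$. In formal horizontal bases, the $h_j$ are constant linear maps $W_2\to W_1$. Consider the variety of triples
\[
(F_1,F_2,h)\in\check D\times\check D_2\times\langle h_1,\dots,h_c\rangle,\qquad h\text{ invertible},\quad F_1=hF_2,
\]
and let $Z$ be the closure of its image in $\check D\times\check D_2$. Scalars act trivially on flags, so $\dim Z\leq\dim\check D_2+c-1$. By Proposition \ref{large}(2),
\[
\codim Z\geq\dim\check D-b-1>N.
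\]
By hypothesis, the composite of $\Spec\gamma$ with the formal period map lifts to the variety of triples. Its source is reduced, so it factors through $Z$. Thus $\gamma$ kills the ideal of $\Psi^{-1}(Z)$ in the analytic local ring $\OO^{\mathrm{an}}_{S,z}$. The kernel of $\gamma$ is prime, so it contains the ideal of some irreducible component $T$ of $\Psi^{-1}(Z)$.

Since $\gamma$ is surjective and completion preserves dimension, $\dim T\geq N$. Since $\gamma$ is injective on $\OO(S)$, the germ $T$ is Zariski dense. But Theorem \ref{AS}, applied to $\widetilde S$, gives
\[
\dim T\leq2N-\codim Z<N,
\]
a contradiction.

Therefore $\mathfrak h\cap\mathfrak g_1=0$, so $\mathfrak h$ injects into $\mathfrak g_2$. By comparing dimensions, $\mathfrak h$ is the graph of an isomorphism $\mathfrak g_1\to\mathfrak g_2$. As $b>8$, every such isomorphism is induced by a linear isomorphism $W_1\to W_2$. So $\Hom_{\mathfrak h}(W_1,W_2)$ is a line, spanned by an isomorphism.

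Pass to a connected finite \'etale cover of $\widetilde S$ on which the algebraic monodromy group is connected. There, the flat rational sections of $\Hom(\mathbb H_1,\mathbb H_2)$ form a line. By the theorem of the fixed part \cite[\S4.1]{Deligne}, this line is a Hodge substructure of every fibre. It has rank one and weight zero, so it has type $(0,0)$. Hence $\mathbb H_1$ and $\mathbb H_2$ have isomorphic fibres at every point of the cover, and the cover maps onto $S$.
\end{proof}

\begin{lemma}\label{torelli}
Let $(n,d)$ be a Torelli pair and let $S$ be a Hodge correspondence. Then $X_f$ and $X_{f'}$ are projectively equivalent for every $(f,f')\in S(\C)$.
\end{lemma}

\begin{proof}
The points of $S$ whose first coordinate is very general are Zariski dense, and at these points $X_f\cong X_{f'}$. Under $(*)$, every isomorphism of smooth hypersurfaces preserves the hyperplane class, and so is a projective equivalence \cite{MM}. Smooth hypersurfaces of degree at least three are stable \cite[Proposition 4.2]{GIT}, so they have a separated geometric quotient. Projective equivalence is therefore a closed condition on $U\times U$, and it holds on all of $S$.
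\end{proof}

\section{From the local representation to the point counts}\label{proof}

\subsection{The proof of Theorem \ref{local}}

\begin{proof}
We keep the notation of Section \ref{inertia}. Theorem \ref{padic} applies to $\mathbb V_p$ on $U_{\Q_p}$. It also applies on $U_2$, since $U_1$ is dense in $U_2$. Cover $\Omega_p$ by finitely many polydiscs $\B=f_0+p^k\B^N$ as in part (2) of that theorem, with centres $f_0\in\Omega_p$. In the same way, cover the compact set of Lemma \ref{compact} by finitely many polydiscs $\B'\subset U_2^{\mathrm{an}}$, with centres $y_0$.

For each pair $(\B,\B')$ put
\[
\mathcal H=\Hom_\varphi\big(\Dpst(\mathbb V_{p,y_0}),\Dpst(V_{f_0,p})\big).
\]
Discard the pair if $\mathcal H$ contains no isomorphism. Otherwise, by Lemma \ref{centraliser}, $\mathcal H$ has a $\Q_p$-basis $h_1,\dots,h_c$ with $c\leq b+2$. Over some finite extension $L'/L$, each $h_j$ is a linear map from the horizontal sections of $\DdR(\mathbb V_p)$ on $\B'$ to those on $\B$. For $y\in\B'$ and $u\in\B$, let $F'(y)$ and $F(u)$ be the filtrations that the fibres at $y$ and $u$ induce on these two spaces. Define
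\[
\Sigma=\Big\{(u,y,\lambda)\in\B\times\B'\times\B^c:\ \Big(\sum_j\lambda_jh_j\Big)F'^{\,i}(y)\subset F^i(u)\text{ for all }i\Big\}.
\]
This is a closed analytic subset defined over $L'$. Lemma \ref{sections} gives a closed subset of $\B(\Q_p)$ of measure zero. Let $E_p$ be the intersection of $\Omega_p$ with the union of these finitely many sets.

Now let $f$ and $f'$ be as in the theorem. Lift $f'$ to a point $y\in U_1(L)$. By Lemma \ref{compact}, there is a pair with $f\in\B$ and $y\in\B'$. The potential isomorphism, composed with parallel transport on both sides, gives an invertible $h\in\mathcal H$ which takes $F'(y)$ to $F(f)$. After scaling, $h=\sum\lambda_jh_j$ with $\lambda\in\Z_p^c$. Thus $(f,y,\lambda)\in\Sigma(L')$.

Since $f\notin E_p$, this point lies on an analytic section
\[
u\longmapsto(u,y(u),\lambda(u))
\]
of $\Sigma$, defined on a polydisc $\B_0$ around $f$. Shrinking $\B_0$, we may assume that $y(u)\in U_1$ and that $\sum\lambda_j(u)h_j$ is invertible on all of $\B_0$. The two filtrations have the same type, so this map is a filtered isomorphism.

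Let $s(u)$ be the image of $y(u)$ in $U$. Then $s(f)=f'$, and the hypotheses of Proposition \ref{key} hold. This proves (1). Part (2) follows from Lemma \ref{torelli}, because projective equivalence over $\C_p$ implies projective equivalence over $\overline\Q_p$.
\end{proof}

\subsection{The proof of Theorem \ref{main}}

We need the following variant of a theorem of Rajan \cite{Rajan}.

\begin{lemma}\label{rajan}
Let $r$ be a prime, and let $\rho,\rho':G_K\to\GL_b(\Q_r)$ be continuous and unramified at almost all primes. Suppose that $\rho$ is absolutely irreducible on every open subgroup. If the traces of Frobenius agree on a set of primes of positive upper density, then $\rho$ and $\rho'$ are potentially isomorphic.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the image of $\rho\oplus\rho'$. The set on which the traces agree is closed and analytic in $\Gamma$, and it has positive measure by the Chebotarev theorem. So it contains a coset $g\Gamma'$ of an open subgroup. By linearity, $\tr\rho(ga)=\tr\rho'(ga)$ for all $a\in\Q_r[\Gamma']$.

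Suppose that $\rho$ and $\rho'$ are not isomorphic on $\Gamma'$. They have the same dimension, so $\rho|_{\Gamma'}$ is not a composition factor of $\rho'|_{\Gamma'}$. Hence the annihilator of $\rho'$ in $\Q_r[\Gamma']$ has non-zero image under $\rho$. This image is a two-sided ideal of $M_b(\Q_r)$, so it is the whole ring. Choose $a$ with $\rho'(a)=0$ and $\rho(a)=\rho(g)^{-1}$. The equality of traces gives $b=0$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal G$ be the set of all $f\in\OO_K^N\cap U(K)$ with the stated property. We show that its lower density is at least $1-\varepsilon$ for every $\varepsilon>0$.

Choose $\mathfrak p$ as in Proposition \ref{regular}. The set $\Omega_p\setminus E_p$ is open and has measure greater than $1-\varepsilon$, so it contains a finite union of congruence classes of measure greater than $1-\varepsilon$. Hence the forms $f\in\OO_K^N$ whose image at $\mathfrak p$ lies in $\Omega_p\setminus E_p$ have lower density greater than $1-\varepsilon$.

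We remove two sets of density zero from these forms.
\begin{enumerate}
\item[(a)] Let $r\in\{\ell,p\}$. By Hilbert irreducibility \cite[\S10.6]{SerreMW}, for $f$ outside a thin set the image of $G_K$ in $\GL(V_{f,r})$ equals that of $\pi_1(U_K)$. Then $V_{f,r}$ is absolutely irreducible on every open subgroup, by Proposition \ref{large}(1). Thin sets have density zero \cite[\S13.1]{SerreMW}.
\item[(b)] Outside a proper closed subset of $U_K$, the hypersurface $X_f$ has no non-trivial projective automorphism over $\overline K$ \cite{MM}.
\end{enumerate}

Let $f$ be one of the remaining forms, and let $f'\in U(K)$ have the same point counts at a set of primes of positive upper density. By \eqref{count} and Lemma \ref{rajan}, $V_{f,r}$ and $V_{f',r}$ are potentially isomorphic for $r=p$ and for $r=\ell$. We restrict to a decomposition group at $\mathfrak p$. Since $X_f$ has good reduction there, inertia acts on $V_{f',\ell}$ through a finite group. So Theorem \ref{local} applies.

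Every embedding $K\to\C$ extends, along $K\subset K_{\mathfrak p}\subset\C_p$, to an isomorphism $\C_p\to\C$. This gives (1). If $(n,d)$ is a Torelli pair, $X_f$ and $X_{f'}$ are projectively equivalent over $\overline\Q_p$, hence over $\overline K$. By (b) the equivalence is unique. It is therefore fixed by $G_K$ and defined over $K$, which gives (2). Thus $f\in\mathcal G$.
\end{proof}

\section{Applications}\label{applications}

We end with three consequences. In all of them $(n,d)$ is a Torelli pair satisfying $(*)$.

\begin{enumerate}
\item \emph{The isogeny theorem.} Fix a prime $r$. For $f$ in a set of density one and for every $f'\in U(K)$, each linear map $V_{f',r}\to V_{f,r}$ that commutes with an open subgroup of $G_K$ is a $\Q_r$-multiple of the map induced by an algebraic correspondence.

Indeed, by the argument in (a) above, we may assume that $f\in\mathcal G$ and that $V_{f,r}$ is absolutely irreducible on every open subgroup. A non-zero map as above is then an isomorphism of $G_{K'}$-modules, for some finite Galois extension $K'/K$. The point counts agree at almost all primes that split completely in $K'$, so $X_f\cong X_{f'}$ by Theorem \ref{main}. By Schur's lemma, the map is a multiple of the one induced by the graph of this isomorphism.

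\item \emph{The Tate conjecture for products.} Let $n$ be odd. The even degree cohomology of $X_f\times X_{f'}$ is the sum of $V_{f,r}\otimes V_{f',r}$ and of the span of the products of powers of the two hyperplane classes. So, for the same set of forms $f$ and for every $f'\in U(K)$, all $r$-adic Tate classes on $(X_f\times X_{f'})_{\overline K}$, in every codimension, lie in the span of the algebraic classes.

\item \emph{The Grothendieck ring of varieties.} Let $f\in\mathcal G$ and $f'\in U(K)$, and suppose that $[X_f]-[X_{f'}]$ is annihilated by a power of $[\mathbb A^1]$ in $K_0(\mathrm{Var}_K)$. Spreading out this relation shows that the point counts agree at almost all primes. Hence $X_f\cong X_{f'}$ over $K$.
\end{enumerate}

\end{document}
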